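\documentclass[a4paper,10pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{geometry}

\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\RHom{\mathrm{RHom}}
\def\per{\mathrm{per}\,}
\def\Mon{\mathrm{Mon}}
\def\cl{\mathrm{cl}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}_2}
\def\mW{\mathcal{W}}
\def\mP{\mathcal{P}}
\def\mE{\mathcal{E}}
\def\tA{\tilde{A}}
\def\tB{\tilde{B}}
\def\tQ{\tilde{Q}}
\def\tS{\tilde{\Sigma}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\title{Surface models and derived equivalence classification\\ of string algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We attach to every string algebra a finite set of surface models, each carrying a line field and a monodromy composed of Dehn twists. We prove that these data classify string algebras up to derived equivalence, without any restriction on oriented cycles, global dimension or derived representation type. In finite global dimension the monodromy is a mapping class, and the classification becomes a conjugacy problem on a surface.
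\end{abstract}

\section{Introduction}

String algebras form one of the basic classes of tame algebras, and their modules have been understood since the work of Butler and Ringel \cite{BR}. The class contains the gentle algebras and the Nakayama algebras.

For gentle algebras the derived categories are understood as well. Avella-Alaminos and Gei\ss\ \cite{AG} found a combinatorial derived invariant. Later these categories were described by curves on a marked surface with a line field \cite{HKK}, \cite{LP}, \cite{OPS}. Amiot, Plamondon and Schroll \cite{APS} and Opper \cite{Opper} proved that this surface is a complete derived invariant; see \cite{Opper2} for the graded case.

Much less is known for other string algebras. Their derived categories are often wild, already for Nakayama algebras \cite{BGV}, so one cannot expect to describe all complexes by curves. There are results on selfinjective Nakayama algebras \cite{Asashiba} and on families of linear Nakayama algebras \cite{HS}, \cite{Ladkani}, \cite{LMR}, \cite{FOS}. Briggs and Rubio y Degrassi \cite{BRD} showed that a derived equivalence class contains only finitely many monomial algebras, and that their quivers have fundamental groups of the same rank. To our knowledge, no complete derived invariant of string algebras appears in the literature.

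\smallskip

In this paper we give such an invariant. A \emph{model} of a string algebra $A$ (Definition~\ref{model}) consists of a surface $\Sigma$ with a line field $\eta$, a covering of $\Sigma$, and one simple closed curve in this covering for each vertex of the universal cover of the quiver. Two curves meet when the vertices are joined by a non-zero path. There is an explicit \emph{standard model}, and there are only finitely many models. The ordered product of the Dehn twists along all the curves is the \emph{monodromy}. This product is in general infinite, but the intersection numbers which it defines on arcs are finite.

Two models are \emph{equivalent} if a diffeomorphism matches their line fields, coverings and monodromies; it need not match the curves. Let $\Mon(A)$ be the finite set of equivalence classes of models of $A$. Our main result is the following theorem.

\begin{thm}\label{main}
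For string algebras $A$ and $B$ over an algebraically closed field, the following are equivalent:
\begin{itemize}
\item[a)] $A$ and $B$ are derived equivalent;
\item[b)] $\Mon(A)=\Mon(B)$;
\item[c)] a standard model of $A$ is equivalent to some model of $B$.
\end{itemize}
\end{thm}

If the global dimension is finite, the covering can be dropped from the invariant, and the monodromy is an ordinary mapping class.

\begin{thm}\label{main_finite}
Let $A$ and $B$ be string algebras of finite global dimension. The monodromy of each of their models is given by a mapping class of the compact surface, relative to its boundary. Let $(\Sigma,\eta,\varphi)$ be the surface, line field and mapping class of a standard model of $A$. Then $A$ and $B$ are derived equivalent if and only if there are a model of $B$, with data $(\Sigma',\eta',\varphi')$, and an orientation preserving diffeomorphism $h:\Sigma\to\Sigma'$ such that
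$$h_*\eta\simeq\eta' \qquad\text{and}\qquad h\varphi h^{-1}\simeq\varphi' \ \text{ relative to } \partial\Sigma'.$$
\end{thm}

It follows that derived equivalence of string algebras does not depend on the algebraically closed ground field. It also follows that derived equivalence is decidable in finite global dimension when the quiver has at most one cycle, as for Nakayama algebras (Corollary~\ref{decidable}). We do not claim an algorithm for comparing monodromies in general.

\smallskip

The curves play the role of vanishing cycles, and the comparison between a directed algebra and the Fukaya category of a fibre in Section~4 follows ideas of Seidel \cite{Seidel}, \cite{Seidel2}. Sugiyama \cite{Sugiyama} realised linear quivers with relations by curves on surfaces in order to compute Koszul duals. We pass to the universal cover to treat oriented cycles and infinite global dimension, and we show that the monodromy alone recovers the derived category.

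The paper has four further sections. Section~2 fixes notation for string algebras and their coverings. In Section~3 we define models, construct the standard one and prove finiteness. Section~4 expresses the monodromy in terms of the derived category. The two theorems are proved in Section~5.

\section{String algebras and their coverings}

Let $K$ be an algebraically closed field and $D=\Hom_K(-,K)$. All functors are $K$-linear. We write $\Hom^d(X,Y)=\Hom(X,Y[d])$ and $\Hom^*=\bigoplus_d\Hom^d$.

\begin{dfn}
Let $Q$ be a finite connected quiver with at least one arrow, and let $I$ be an admissible ideal generated by paths. Then $A=KQ/I$ is a \emph{string algebra} if
\begin{itemize}
\item[1)] at most two arrows start and at most two arrows end at each vertex;
\item[2)] each arrow can be continued to a non-zero path of length two by at most one arrow on the left and by at most one arrow on the right.
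\end{itemize}
\end{dfn}

Let $\tQ$ be the tree which is the universal cover of $Q$. Its deck group $G=G_A$ is free of rank $|Q_1|-|Q_0|+1$. We write $x\prec y$ if $x\neq y$ and there is a path from $x$ to $y$ in $\tQ$ which is non-zero in $A$. The covering category $\tA$ has the objects $x\in\tQ_0$. The space $\tA(x,y)$ is $K$ if $x=y$ or $x\prec y$, and zero otherwise.

Modules are contravariant functors. We denote by $P_x=\tA(-,x)$ and $S_x$ the projective and simple modules, by $D^b(\tA)$ the bounded derived category of finite dimensional modules, and by $\per\tA$ the perfect complexes. For $X,Y\in\per\tA$, the push-downs to $A$ satisfy
\begin{equation}\label{push}
\Hom^d(\bar X,\bar Y)=\bigoplus_{g\in G}\Hom^d(X,gY).
\end{equation}
A finite subtree $U\subset\tQ$ defines an algebra $A_U$ of finite global dimension. As $U$ is convex, morphisms in $D^b(\tA)$ between complexes with cohomology supported on $U$ can be computed over $A_U$. In particular, $\Hom^*(X,Y)$ is finite dimensional for all $X,Y\in D^b(\tA)$.

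By 1) and 2), the arrows at a vertex of $Q$ can be distributed over two slots. Each slot receives at most one incoming and at most one outgoing arrow, and two arrows with non-zero product share a slot. Fix such a distribution and lift it to $\tQ$. Following the arrows from slot to slot, we obtain directed paths in $\tQ$ which we call \emph{lines}. A line is finite (possibly a single vertex), or two-sided infinite and periodic. Every vertex lies on exactly two lines, and every non-zero path lies in a line. The graph with the lines as nodes and the vertices of $\tQ$ as edges is a tree.

Let $\Delta$ be the graph on $\tQ_0$ with an edge between $x$ and $y$ whenever $x\prec y$.

\begin{lem}\label{chordal}
In an induced subgraph of $\Delta$, every cycle is a sum of $3$-cycles. Every $3$-cycle of $\Delta$ has the form $x\prec y\prec z$ with $x\prec z$.
\end{lem}

\begin{proof}
Since the lines form a tree, the vertices of a simple cycle of $\Delta$ lie on one line. Let $x$ be the first of them, and let $y$ and $z$ be its two neighbours on the cycle, in the order of the line. The path from $y$ to $z$ is part of the non-zero path from $x$ to $z$. Thus $y\prec z$, and we can split off the $3$-cycle $x,y,z$.
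\end{proof}

We also need that $(Q,I)$ is determined by $A$. We include the standard argument; compare \cite{BRD}.

\begin{lem}\label{presentation}
Two presentations of an algebra by admissible ideals generated by paths are isomorphic as bound quivers.
\end{lem}

\begin{proof}
We may assume that they have the same primitive idempotents. Consider the group of automorphisms fixing these idempotents. A torus in it acts faithfully on $\mathrm{rad}/\mathrm{rad}^2$, so it has dimension at most $|Q_1|$. Hence the rescalings of the arrows of either presentation form a maximal torus. After conjugation the two tori coincide. The weights of the arrows are the weights of $\mathrm{rad}/\mathrm{rad}^2$, and each of the corresponding weight spaces of the algebra is spanned by one arrow. So the arrows of the two presentations agree up to scalars.
\end{proof}

\section{Surface models of string algebras}

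A \emph{graded surface} $(\Sigma,\eta)$ is a compact connected oriented surface with non-empty boundary, together with a line field. We pull $\eta$ back to coverings of $\Sigma$. A \emph{grading} of an immersed curve $\gamma$ is a continuous function $\theta_\gamma$ on it such that turning $\eta$ anti-clockwise by $\pi\theta_\gamma$ gives the tangent line. For graded curves in minimal position without common end points, put
$$I(\gamma,\delta)=\sum_{p\in\gamma\cap\delta}q^{\lceil\theta_\gamma(p)-\theta_\delta(p)\rceil}.$$
An \emph{arc} is an embedded graded path with two distinct end points on the boundary, up to isotopy fixing the end points.

For a graded simple closed curve $c$, let $\tau_c$ be the Dehn twist which makes a curve arriving at $c$ turn left. It acts on graded curves and leaves the grading unchanged away from $c$.

Let $a,b$ be simple closed curves and $e$ a simple closed curve or an arc, any two of them meeting exactly once. We say that they \emph{form a triangle} if $e$ can be made disjoint from one of the two smoothings $\tau_a^{\pm1}(b)$ of $a\cup b$. By the bigon criterion \cite{FM}, this means that in general position they bound a triangle.

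\begin{dfn}\label{model}
A \emph{model} of $A$ consists of a graded surface $(\Sigma,\eta)$, a connected regular covering $\tS\to\Sigma$ with deck group $G$, and graded simple closed curves $c_x\subset\tS$ for $x\in\tQ_0$. We require $c_{gx}=gc_x$ and the following conditions:
\begin{itemize}
\item[i)] $I(c_x,c_y)=1$ if $x\prec y$, and $I(c_x,c_y)=0$ if $x\ne y$ are not adjacent in $\Delta$;
\item[ii)] for every $3$-cycle $x,y,z$ of $\Delta$, the curves $c_x,c_y,c_z$ form a triangle;
\item[iii)] the classes $[c_x]$ are a basis of $H_1(\tS;\F)$.
\end{itemize}
\end{dfn}

Let $U\subset\tQ_0$ be finite. Number its elements $x_1,\dots,x_m$ so that paths lead from smaller to larger numbers, and put
$$\varphi_U=\tau_{c_{x_1}}\circ\dots\circ\tau_{c_{x_m}}.$$
By i), this does not depend on the numbering.

\begin{dfn}\label{monodromy}
The \emph{monodromy} of a model is the function
$$\mu(\alpha,\beta)=I(\varphi_U\alpha,\beta)\in\Z[q^{\pm1}].$$
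Here $\alpha,\beta$ are arcs in $\tS$ without common end points, and $U$ is a finite subtree containing every $x$ for which $c_x$ meets $\alpha$ or $\beta$.

Two models, possibly of different algebras, are \emph{equivalent} if there are an orientation preserving diffeomorphism $h:\Sigma\to\Sigma'$, a homotopy $h_*\eta\simeq\eta'$ and a lift $\tilde h:\tS\to\tS'$ to a diffeomorphism of the coverings, such that $\mu'(\tilde h\alpha,\tilde h\beta)=\mu(\alpha,\beta)$ for all $\alpha,\beta$.
\end{dfn}

The choice of $U$ is irrelevant. Indeed, if $V\supset U$ is a larger subtree, then each component of $V\setminus U$ is attached to $U$ by one arrow. Hence $\varphi_V=\psi_1\varphi_U\psi_2$, where $\psi_1$ and $\psi_2$ are products of twists which fix $\alpha$ and $\beta$.

Let $M\subset\partial\Sigma$ contain at least four points of each boundary component. Then $\mu$ is determined by its values on arcs which end over $M$. This is because any four end points can be moved there by lifting an isotopy supported near $\partial\Sigma$, and such an isotopy commutes with the twists.

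\medskip

Now we construct a \emph{standard model}. Let $\ell=(x_i)$ be a line, indexed by an interval of $\Z$. Let $f(i)\geq i$ be the largest $j$ such that the path from $x_i$ to $x_j$ is non-zero. The function $f$ is non-decreasing, so we can choose increasing real numbers $r_i$ with $f(i)<r_i<f(i)+1$.

Let $D_\ell=J\times[0,1]$, where $J$ is a sufficiently large closed interval, or $\mathbb{R}$ if $\ell$ is infinite. The \emph{chord} of $x_i$ in $D_\ell$ is the graph of $\varepsilon(t-i)(r_i-t)$ on $[i,r_i]$, for a small $\varepsilon>0$. It has a left foot $(i,0)$ and a right foot $(r_i,0)$. We make all choices $G$-invariantly.

A vertex $x$ has two chords, one in each of its lines. Glue small boundary intervals around their left feet by a rotation through $180^\circ$, and do the same at their right feet. This gives an oriented surface $\tS$ with a free cocompact action of $G$, and the vertical lines define $\eta$. The two chords of $x$ join to a closed curve $c_x$ transverse to $\eta$. We smooth it and grade it by $0<\theta<1$.

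We single out two arcs for each $x$. The arc $\alpha_x$ is the glued interval at the right feet, graded so that $I(c_x,\alpha_x)=1$. The arc $\gamma_x$ is the vertical leaf through the left feet, graded by $\theta=1$.

\begin{prop}\label{standard}
These data are a model of $A$, with the following properties:
\begin{itemize}
\item[1)] all the arcs $\alpha_x$ and $\gamma_x$ are pairwise disjoint;
\item[2)] $I(c_y,\alpha_x)=\delta_{xy}$, and cutting $\tS$ along all $\alpha_x$ leaves a simply connected surface;
\item[3)] $I(c_y,\gamma_x)$ is $1$ if $y=x$ or $y\prec x$, and $0$ otherwise. If $y\prec x$, then $c_y,c_x,\gamma_x$ form a triangle.
\end{itemize}
\end{prop}

\begin{proof}
For $i<j$, the chords of $x_i$ and $x_j$ meet if and only if $j<r_i$, that is, $x_i\prec x_j$. Then they meet once, and the chord of $x_i$ has the smaller slope there. Since two vertices share at most one line, i) follows. Three pairwise crossing chords lie in one simply connected piece $D_\ell$, which gives ii).

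Property 1) is clear. After cutting along the $\alpha_x$, the pieces $D_\ell$ are glued in the pattern of a tree. This gives 2), and 2) implies iii). Finally, the vertical segment $t=j$ meets the chord of $x_i$ if and only if $i\leq j\leq f(i)$, which gives 3).
\end{proof}

\begin{eg}
For $A=K[t]/(t^r)$ with $r\geq 2$, the standard surface $\Sigma$ is a pair of pants. The curves $c_x$ project to a single curve with $r-1$ double points.

For the Kronecker algebra, the standard surface is a torus with two holes, containing two curves which meet twice. Two curves meeting twice on a sphere with four holes also give a model, with a line field transverse to both. So an algebra can have inequivalent models.
\end{eg}

Next we show that arcs like the $\alpha_x$ exist in every model.

\begin{lem}\label{dual}
In any model, the images of the curves cut $\Sigma$ into discs and collars of boundary components. Moreover, there are pairwise disjoint arcs $\alpha_x$ with $\alpha_{gx}=g\alpha_x$ and $I(c_y,\alpha_x)=\delta_{xy}$.
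\end{lem}

\begin{proof}
Since there are crossing curves, $\chi(\Sigma)<0$. Choose a hyperbolic metric with geodesic boundary and make all $c_x$ geodesic. Their union $\Gamma\subset\tS$ is a connected, locally finite graph. Homology has coefficients in $\F$ unless stated otherwise.

\smallskip

\emph{Step 1: the complement.} Let $N\subset\Sigma$ be a regular neighbourhood of the image of $\Gamma$. Its preimage $\tilde N$ is connected, so $H_1(\tS,\tilde N)=0$ by iii). Let $E$ be the closure of a component of $\Sigma\setminus N$, and let $\tilde E$ be a component of its preimage. By excision, $\tilde E\cap\tilde N$ is connected and its homology surjects onto $H_1(\tilde E)$.

If $\tilde E\cap\tilde N$ is a circle, then $\tilde E=E$ because $G$ is torsion free, and $E$ is a disc or an annulus. If it is a line, then $\tilde E$ is simply connected with infinite cyclic deck group, and $E$ is an annulus. In both cases only one boundary circle of $E$ lies in $N$. This proves the first claim.

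\smallskip

\emph{Step 2: triangles.} Consider three pairwise crossing lifts of curves $c_x$ to the universal cover of $\tS$. We call the convex hull of their crossing points a \emph{triangle}; it may be a point. It lies over a $3$-cycle of $\Delta$, and by ii) there is a triangle over every $3$-cycle.

This triangle is unique up to deck transformations. Indeed, two triangles over $x,y,z$ have the same corners in $\tS$, so their sides differ by integer multiples of $c_x$, $c_y$ and $c_z$. The sum of these multiples is null-homologous over $\Z$, so they all vanish by iii).

Similarly, let $x,y,z,w$ be pairwise adjacent. The alternating sum of the boundaries of their four triangles is a null-homologous integer combination of $c_x,c_y,c_z,c_w$. Hence the three oriented sides which lie on $c_x$ add up to zero.

\smallskip

\emph{Step 3: a point outside all triangles.} Fix a lift $\hat c$ of $c_x$. Form the graph whose vertices are the lifts crossing $\hat c$, two of them being adjacent if they cross. By Step 2, it is a $\Z$-covering of the finite subgraph of $\Delta$ induced on the neighbours of $x$, and $3$-cycles lift to closed paths. By Lemma~\ref{chordal} the covering is trivial, so its components are finite.

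For a component $Z$, let $J_Z\subset\hat c$ be the smallest segment containing the crossing points of its members with $\hat c$. It is a point or a union of sides of triangles. A lift crossing $\hat c$ within $J_Z$ must meet a member of $Z$, so it belongs to $Z$. Thus the $J_Z$ form a locally finite family of disjoint compact segments, and some point $p\in\hat c$ lies in none of them.

The point $p$ lies in no triangle. Otherwise either $\hat c$ carries a side containing $p$, or $\hat c$ cuts two sides of the triangle with $p$ between the two cuts. In both cases $p$ would belong to some $J_Z$.

\smallskip

\emph{Step 4: the arcs.} A closed path in $\Gamma$ determines a closed walk in $\Delta$, by listing the curves along which it runs. This walk determines its homology class up to the classes $[c_x]$. By Lemma~\ref{chordal}, the group $H_1(\Gamma)$ is therefore generated by the $c_x$ and the boundaries of triangles.

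Let $F$ be a disc component of $\tS\setminus\Gamma$, and write $\partial F$ in these generators. By iii), no $c_x$ occurs. Since $\tS$ has no non-zero finite $2$-cycles, $F$ is a sum of images of triangles. So every lift of $F$ is contained in a triangle.

Hence neither of the two regions adjacent to $p$ is a disc, and both project to collars. Choose one point $p$ for each $G$-orbit of curves. In $\Sigma$, join these points to the boundary on both sides by disjoint paths inside the collars. Their lifts, suitably graded, are the required arcs.
\end{proof}

\begin{cor}\label{finite}
Up to diffeomorphism and homotopy, a string algebra has finitely many models, and they can be listed effectively.
\end{cor}

\begin{proof}
Perturb the geodesics into general position. Their image in $\Sigma$ is a $4$-valent ribbon graph. Its vertices are labelled by the non-zero paths of positive length in $Q$, and its immersed circles by $Q_0$. There are finitely many such labelled graphs. By Lemma~\ref{dual}, $\Sigma$ is obtained by capping off some boundary circles with discs. The labels and i) determine the covering, the line field and the gradings along the graph, up to homotopy. Hence they determine them on $\Sigma$.

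For each candidate one can check whether these data extend over the discs and whether ii) holds. One can also check whether every circle has an edge with collars on both sides, as it must by Lemma~\ref{dual}. If so, we obtain arcs $\alpha_x$, and iii) says that the connected surface obtained by cutting $\tS$ along them is simply connected. Its quotient by $G$ has Euler characteristic $\chi(\Sigma)+|Q_0|$. Since finitely generated free groups are Hopfian, iii) is then equivalent to $\chi(\Sigma)=-|Q_1|$.
\end{proof}

\section{Fukaya categories of surface models}

Let $(\Sigma,\eta)$ be a graded surface. Fix a finite set $M\subset\partial\Sigma$ with at least four points on each boundary component. The partially wrapped Fukaya category of $(\Sigma,M,\eta)$ is the perfect derived category of a homologically smooth, finite dimensional graded gentle algebra $\Lambda$. We use the following description of it. In this section, paths are graded and end in $M$. A \emph{boundary segment} is a path along the boundary between neighbouring points of $M$.

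\begin{thm}[{\cite[Sections 3 and 4]{HKK}, \cite[Sections 2--5]{OPS}}]\label{dictionary}
The category $\per\Lambda$ has the following properties.
\begin{itemize}
\item[1)] Its indecomposable objects correspond bijectively to the homotopy classes of non-trivial paths, and of primitive graded closed curves with an indecomposable local system.
\item[2)] For paths or closed curves with local systems of rank one, which are not homotopic and have no common end point, $\sum_d\dim\Hom^d(\gamma,\delta)\,q^d=I(\gamma,\delta)$. A common end point gives one further basis morphism, in the direction prescribed by the orientation.
\item[3)] An indecomposable object $X$ has $\End^*(X)=K$ if and only if it is an arc. An indecomposable object $C$ on a closed curve has $\dim\End^*(C)=2$ if and only if the curve is simple and the rank is one. We then call $C$ \emph{spherical}. In this case, for all $X$, composition gives a perfect pairing
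$$\Hom^{1-d}(X,C)\times\Hom^d(C,X)\to\Hom^1(C,C)\cong K.$$
\item[4)] The cone of the morphism belonging to an intersection point or a common end point is obtained by resolving that point.
\end{itemize}
\end{thm}

For a spherical object $C$ on a curve $c$, the twist $T_C(X)=\mathrm{Cone}(\Hom^*(C,X)\otimes C\to X)$ is an autoequivalence \cite{ST}. By 4), if $X$ is a path or a spherical object meeting $c$ at most once, then $T_CX$ lies on the image of its curve under $\tau_c$. The next lemma is well known in other settings \cite{Seidel}, \cite{Opper}.

\begin{lem}\label{twist}
If $c$ is non-separating, then $T_C\alpha\cong\tau_c\alpha$ for every arc $\alpha$.
\end{lem}

\begin{proof}
By 3), $T_C\alpha$ is an arc. The functor $T_C$ fixes the boundary segments, and morphisms from these detect the end points of an arc and its grading there. So $T_C\alpha$ and $\tau_c\alpha$ have the same end points and the same grading near them.

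Choose a triangulation whose vertices are points of $M$ other than the end points of $\alpha$, and whose edges meet $c$ at most once. For this, start with an annulus around $c$ having one vertex on each side. Every edge $\beta$ satisfies $T_C\beta\cong\tau_c\beta$, so
$$I(\tau_c\beta,T_C\alpha)=I(\beta,\alpha)=I(\tau_c\beta,\tau_c\alpha).$$
An arc is determined by its end points and its intersection numbers with a triangulation.
\end{proof}

Now fix a model of $A$. The covering $\tS$ defines a covering category $\tilde\Lambda$ of $\Lambda$, and we put $\mW=\per\tilde\Lambda$. This is a dg enhanced category with an action of $G$.

Theorem~\ref{dictionary} and Lemma~\ref{twist} hold for $\mW$, with paths ending over $M$. Indeed, each statement involves only finitely many objects of $\tilde\Lambda$ and a compact part of $\tS$. Since $G$ is residually finite, these embed into a finite covering of $\Sigma$. Note that each $c_x$ is non-separating, as it crosses another closed curve once.

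\begin{lem}\label{product}
Let $C_a,C_b$ be spherical objects on curves $a,b$. Let $X$ be an arc $e$, or a spherical object on a curve $e$ with $[e]\neq[a]+[b]$ in $H_1(\tS;\F)$. Assume that $I(a,b)=I(b,e)=I(a,e)=1$. Then the composition of non-zero morphisms $C_a\to C_b\to X$ is non-zero if and only if $a,b,e$ form a triangle.
\end{lem}

\begin{proof}
The cone of $C_a\to C_b$ lies on $\tau_ab$. The composition is non-zero if and only if this cone has no morphisms to shifts of $X$, that is, if and only if $e$ can be made disjoint from $\tau_ab$.

It remains to exclude the other smoothing. The space $\Hom^*(C_b,C_a)$ is $K$ in degree $1$, so $\Hom^*(C_b,T_{C_a}X)$ has Euler characteristic $2$. Hence $b$ cannot be made disjoint from $\tau_ae$. Equivalently, $e$ cannot be made disjoint from $\tau_a^{-1}b$.
\end{proof}

Choose spherical objects $C_x$ on the curves $c_x$ with $C_{gx}=gC_x$, and let $\mE$ be the full dg subcategory on them. By i), its cohomology lies in degrees $0$ and $1$. By ii) and Lemma~\ref{product}, there is an equivariant isomorphism $H^0(\mE)\cong\tA$. Thus the dg subcategory $\mE_{\leq0}\subset\mE$ obtained by truncating the morphism complexes is equivariantly quasi-isomorphic to $\tA$. Extension and restriction along $\mE_{\le0}\to\mE$ give $G$-equivariant functors
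$$L:\per\tA\to\mW,\qquad R:\mW\to D^b(\tA)$$
with $LP_x=C_x$ and $\Hom^*(LZ,X)=\Hom^*(Z,RX)$.

For arcs as in Lemma~\ref{dual} we have $R\alpha_x\cong S_x$. In a standard model we also have
\begin{equation}\label{projective}
R\gamma_x\cong P_x.
\end{equation}
Indeed, by Proposition~\ref{standard}, $R\gamma_x$ is a module with the dimension vector of $P_x$, and by Lemma~\ref{product} it is generated at $x$.

For $Z\in\per\tA$ with class $\sum m_x[P_x]$ in the Grothendieck group, put $\cl(Z)=\sum m_x[c_x]\in H_1(\tS;\F)$. By additivity, every path $\beta$ satisfies
\begin{equation}\label{class}
\dim\Hom^*(LZ,\beta)\equiv\cl(Z)\cdot\beta \pmod 2.
\end{equation}
A homology class is determined by its intersection numbers with paths. So if $LZ$ is spherical, its curve has the class $\cl(Z)$.

\begin{lem}\label{sequence}
For $Z,Z'\in\per\tA$ there is a long exact sequence
$$\dots\to\Hom^d(Z,Z')\xrightarrow{L}\Hom^d(LZ,LZ')\to D\Hom^{1-d}(Z',Z)\to\Hom^{d+1}(Z,Z')\to\dots$$
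If $\End^*(Z)=K$, then $LZ$ is spherical.
\end{lem}

\begin{proof}
The cone of the bimodule map $\mE_{\leq0}\to\mE$ is $H^1(\mE)[-1]$. So the first claim follows once we know that $H^1(\mE)\cong D\tA$ as a bimodule.

Choose isomorphisms $\mathrm{tr}_x:\Hom^1(C_x,C_x)\to K$. For an arrow $a:x\to y$ and $0\neq b\in\Hom^1(C_y,C_x)$, both $ba$ and $ab$ are non-zero by Theorem~\ref{dictionary}. Since $\tQ$ is a tree, we can rescale so that $\mathrm{tr}_x(ba)=\mathrm{tr}_y(ab)$ for all arrows. Moving one arrow at a time gives the same identity for paths. Hence $b\mapsto\mathrm{tr}(b\,-)$ is a bimodule isomorphism.

If $\End^*(Z)=K$, then $\End^*(LZ)=K\oplus K[-1]$, so $LZ$ is indecomposable. The objects $C_x$, and hence $LZ$, have no morphisms from or to shifts of boundary segments. So $LZ$ is not a path, and it is spherical by Theorem~\ref{dictionary}.
\end{proof}

For a finite set $U$, let $\mP_U\subset\per\tA$ be the thick subcategory generated by the $P_x$ with $x\in U$. The restriction of $L$ to $\mP_U$ has a right adjoint $R_U$. If $U$ is a subtree, then $\mP_U\cong D^b(A_U)$, and $R_UX$ is the restriction of $RX$ to $U$.

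\begin{prop}\label{formula}
For every arc $\alpha$, the cone of the counit $LR_U\alpha\to\alpha$ is $\varphi_U\alpha$. If $\alpha,\beta$ are arcs without common end points, then the coefficient of $q^d$ in $\mu(\alpha,\beta)$ is
$$\dim\ker R^d+\dim\mathrm{coker}\,R^{d-1},$$
where $R^d:\Hom^d(\alpha,\beta)\to\Hom^d(R\alpha,R\beta)$ is induced by $R$.
\end{prop}

\begin{proof}
Denote the cone by $\Phi_U$. Let $x$ be the first element of $U$ and $U'=U\setminus\{x\}$. Then $\Hom^*(\mP_{U'},P_x)=0$, so there is a triangle
$$R_{U'}\alpha\to R_U\alpha\to V\otimes P_x$$
with a graded vector space $V$. The octahedral axiom gives a triangle $V\otimes C_x\to\Phi_{U'}\to\Phi_U$. It also gives a morphism from the image under $L$ of the displayed triangle to the triangle $LR_{U'}\alpha\to\alpha\to\Phi_{U'}$.

The map $\Hom^*(P_x,R_{U'}\alpha)\to\Hom^*(C_x,LR_{U'}\alpha)$ is bijective by Lemma~\ref{sequence}. The map $\Hom^*(P_x,R_U\alpha)\to\Hom^*(C_x,\alpha)$ is bijective by adjunction. By the five lemma, $V\to\Hom^*(C_x,\Phi_{U'})$ is bijective. Hence $\Phi_U\cong T_{C_x}\Phi_{U'}$, and the first claim follows from Lemma~\ref{twist} by induction.

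Now let $U$ be a subtree as in Definition~\ref{monodromy}. It supports $R\alpha$ and $R\beta$, so
$$\Hom^*(LR_U\alpha,\beta)=\Hom^*(R_U\alpha,R_U\beta)=\Hom^*(R\alpha,R\beta).$$
Applying $\Hom(-,\beta)$ to the triangle $LR_U\alpha\to\alpha\to\varphi_U\alpha$ gives the second claim.
\end{proof}

\begin{cor}\label{disjoint}
If $\alpha$ and $\beta$ are disjoint arcs, then
$$\sum_d\dim\Hom^d(R\alpha,R\beta)\,q^d=q^{-1}\mu(\alpha,\beta).$$
If $\alpha^+$ is a parallel copy of $\alpha$, then $R\alpha^+\cong R\alpha$.
\end{cor}

\begin{proof}
For disjoint arcs, $\Hom^*(\alpha,\beta)=0$. A parallel copy is obtained by sliding the end points along the boundary, hence by taking cones with boundary segments. These are annihilated by $R$.
\end{proof}

\section{Derived equivalence classification of string algebras}

We start with the tools from derived Morita theory. A \emph{tilting complex} over $A$ is a perfect complex $T$ which generates $\per A$ as a thick subcategory and satisfies $\Hom^d(T,T)=0$ for $d\neq0$.

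\begin{thm}[Rickard \cite{Rickard}]\label{Rickard}
An algebra $B$ is derived equivalent to $A$ exactly when it is the endomorphism algebra of a tilting complex over $A$.
\end{thm}

We need to lift such complexes to $\tA$. The first part of the following proof is the argument of \cite{HZS} and \cite{Rouquier}.

\begin{lem}\label{lift}
Every $T\in\per A$ with $\Hom^1(T,T)=0$ is the push-down of an object of $\per\tA$.
\end{lem}

\begin{proof}
First we show that $T$ is gradable for any assignment of integer degrees to the arrows. The differentials on the terms $T^i$ form a variety, on which $\mathbf{H}=\prod\mathrm{Aut}(T^i)$ acts. The orbit of $d_T$ is open because $\Hom^1(T,T)=0$ \cite{HZS}. The grading defines an action of $K^*$ which normalises $\mathbf{H}$. Since $K^*$ is connected, it preserves this orbit.

So the stabiliser of $d_T$ in $\mathbf{H}\rtimes K^*$ maps onto $K^*$. It therefore contains a one-parameter subgroup inducing $t\mapsto t^m$ for some $m>0$. Giving the vectors of weight $w$ the degree $\lfloor w/m\rfloor$ makes $T$ a graded complex.

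We may assume $G\neq1$. Since $G$ is residually a finite $2$-group, there are normal subgroups $G=G_0\supset G_1\supset\dots$ with trivial intersection, each of index two in the preceding one. As $G_i$ is free, the double covering $\tA/G_{i+1}\to\tA/G_i$ is a quotient of a $\Z$-covering. By the first part, we can lift $T$ successively to all $\tA/G_i$; each lift again has no self-extensions in degree one.

The number of indecomposable projective summands stays the same under lifting. So the paths occurring in the differential form a subgraph of $\tQ/G_i$ of bounded size. The girth of $\tQ/G_i$ tends to infinity, so for large $i$ this subgraph is a forest. Then the complex lifts to $\tA$.
\end{proof}

\begin{lem}\label{family}
Let $A$ and $B$ be derived equivalent string algebras. Then one can identify $G_B$ with $G=G_A$ and find complexes $T_y\in\per\tA$, indexed by the objects of $\tB$, with the following properties. They satisfy $T_{gy}=gT_y$, they generate $\per\tA$, they have no morphisms of non-zero degree, and the full subcategory on them is equivariantly isomorphic to $\tB$.
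\end{lem}

\begin{proof}
Lift the indecomposable summands of a tilting complex $T$ with endomorphism algebra $B$. Let $\mathcal{T}$ be the full subcategory on all translates of the lifts. These are pairwise non-isomorphic, since they have finite support and $G$ is torsion free. By (\ref{push}), there are no morphisms of non-zero degree and $\mathcal{T}/G\cong B$.

An unbounded complex right orthogonal to all shifts of $\mathcal{T}$ has a push-down right orthogonal to all shifts of $T$, so it is zero. Hence $\mathcal{T}$ generates $\per\tA$. In particular, $\mathcal{T}$ is connected.

The quiver of $\mathcal{T}$ is thus a connected regular covering of the quiver of $B$ with group $G_A$. This gives a surjection $G_B\to G_A$. By symmetry the two free groups have the same rank, so the surjection is an isomorphism. Therefore the quiver of $\mathcal{T}$ is a tree, and its relations are generated by paths. Choosing the arrows of $\mathcal{T}$ equivariantly, we get a presentation of $B$ by paths whose covering category is $\mathcal{T}$. By Lemma~\ref{presentation}, this category is $\tB$.
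\end{proof}

Both directions of the classification use the following change of generators.

\begin{lem}\label{change}
Fix a model of $A$. Let $(Y_j)$ be a family in $\per\tA$, indexed by a free $G$-set, with $Y_{gj}=gY_j$, $\End(Y_j)=K$ and no morphisms of non-zero degree. Then the objects $LY_j$ are spherical, $L$ is fully faithful on morphisms of degree zero between the $Y_j$, and
$$\Hom^*(LY_i,LY_j)\cong\Hom(Y_i,Y_j)\oplus D\Hom(Y_j,Y_i)[-1].$$
If the curves of the $LY_j$ form a model of a string algebra, then the restriction functor defined by these objects is isomorphic to $\RHom(Y,R(-))$.
\end{lem}

\begin{proof}
The first claims follow from Lemma~\ref{sequence}. They show that $L$ induces a quasi-isomorphism between the truncated dg categories on the $Y_j$ and on the $LY_j$. The last claim is then the adjunction between $L$ and $R$.
\end{proof}

\begin{prop}\label{necessary}
If $A$ and $B$ are derived equivalent, then every model of $A$ is equivalent to a model of $B$.
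\end{prop}

\begin{proof}
Take the complexes $T_y$ of Lemma~\ref{family}, and let $c'_y$ be the graded simple closed curve of $LT_y$. We show that these curves form a model of $B$ on the same covering.

The classes of the $T_y$ are a basis of the Grothendieck group of $\per\tA$. Since $[c'_y]=\cl(T_y)$, condition iii) holds. In particular, no two of the curves are homotopic, so i) follows from Lemma~\ref{change} and Theorem~\ref{dictionary}. For a $3$-cycle $x\prec y\prec z$ of the graph of $B$, the composition $LT_x\to LT_y\to LT_z$ is non-zero. So ii) follows from Lemma~\ref{product}.

By Lemma~\ref{change}, the restriction functor of the new model is the composition of $R$ with the equivalence $\RHom(T,-):D^b(\tA)\to D^b(\tB)$. By Proposition~\ref{formula}, the two monodromies agree on arcs ending over $M$. Hence they agree on all arcs.
\end{proof}

For the converse we build a tilting complex from the arcs $\gamma_x$.

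\begin{prop}\label{sufficient}
If a standard model of $A$ is equivalent to a model of $B$, then $A$ and $B$ are derived equivalent.
\end{prop}

\begin{proof}
We identify the two graded surfaces, their coverings and their deck groups. Objects and functors belonging to $B$ carry a prime. Let $\alpha_x,\gamma_x$ be the arcs of the standard model, and let $\alpha'_y$ be the arcs given by Lemma~\ref{dual} for the model of $B$. Choose $M$ so that all these arcs, and a parallel copy of each, end over $M$.

The monodromies are equal. So by Corollary~\ref{disjoint},
\begin{equation}\label{compare}
\dim\Hom^d(R'\alpha,R'\beta)=\dim\Hom^d(R\alpha,R\beta)
\end{equation}
for all $d$, whenever $\alpha$ and $\beta$ are disjoint or equal arcs from these families. This holds for every choice of the spherical objects $C_x$. Put
$$Y_x=R'\gamma_x\in D^b(\tB).$$

\emph{Step 1: $Y_x$ is perfect.} For all but finitely many $y$, the arc $\alpha'_y$ is disjoint from $\gamma_x$ and from $c_x$. For such $y$, equations (\ref{projective}) and (\ref{compare}) give
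$$\dim\Hom^*(Y_x,S'_y)=\dim\Hom^*(P_x,R\alpha'_y)=\dim\Hom^*(C_x,\alpha'_y)=0.$$
For the remaining $y$ this space is finite dimensional. So the minimal projective resolution of $Y_x$ is finite.

\smallskip

\emph{Step 2: the $Y_x$ form the category $\tA$.} By (\ref{projective}) and (\ref{compare}), the space $\Hom^*(Y_x,Y_z)$ has the same graded dimension as $\Hom^*(P_x,P_z)$. So Lemma~\ref{change} applies to the model of $B$, and $L'Y_x$ is a spherical object on some curve $d_x$.

In the same way, $\Hom^*(L'Y_x,\alpha_z)=\Hom^*(Y_x,R'\alpha_z)$ has the graded dimension of $\Hom^*(P_x,S_z)$. Hence $I(d_x,\alpha_z)=\delta_{xz}$. The complement of the arcs $\alpha_z$ is simply connected, so $d_x=c_x$ as graded curves.

We may therefore choose $C_x=L'Y_x$ in the standard model. By Lemma~\ref{change}, the full subcategory on the $Y_x$ is equivariantly isomorphic to $H^0(\mE)\cong\tA$. Moreover,
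$$R\cong F\circ R',\qquad\text{where } F=\RHom(Y,-).$$

\emph{Step 3: the $Y_x$ generate $\per\tB$.} Put $X_y=FS'_y\cong R\alpha'_y$. Since the arcs $\alpha'_y$ are pairwise disjoint, (\ref{compare}) gives
\begin{equation}\label{negative}
X_y\neq0\qquad\text{and}\qquad\Hom^d(X_z,X_y)=0\ \text{ for all } y,z \text{ and } d<0.
\end{equation}
On unbounded derived categories, $F$ has a fully faithful left adjoint $E$ with $EP_x=Y_x$. The $Y_x$ are perfect and form finitely many orbits. So $F$ has bounded cohomological amplitude, and it sends $D^b(\tB)$ to $D^b(\tA)$.

Let $P'$ be an indecomposable projective $\tB$-module, and let $Z$ be the cone of $EFP'\to P'$. Then $FZ=0$. The complex $Z$ is bounded above and has finite dimensional cohomology in each degree.

Suppose that $Z\neq0$. After a shift, its top cohomology is in degree zero. Choose a morphism $Z\to S'_y$ which is surjective on $H^0$, and complete it to a triangle $Z'\to Z\to S'_y$. Then $Z'$ lies in degrees $\leq0$, and $X_y\cong FZ'[1]$.

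For $m>0$, let $Z'_{<-m}\to Z'\to Z'_{\geq-m}$ be the truncation triangle. The object $FZ'_{\geq-m}[1]$ is a finite iterated extension of objects $X_z[d]$ with $d\geq1$. By (\ref{negative}), it has no non-zero morphism to $X_y$. For large $m$, the same holds for $FZ'_{<-m}[1]$, because its cohomology lies in degrees below that of $X_y$. Hence
$$\Hom(X_y,X_y)=\Hom(FZ'[1],X_y)=0,$$
which contradicts (\ref{negative}).

So $Z=0$, and every $P'$ lies in the localising subcategory generated by the $Y_x$. Since the $Y_x$ are compact, they generate $\per\tB$ as a thick subcategory.

\smallskip

\emph{Step 4: descent.} Choose one $Y_x$ from each orbit and push their sum down to $B$. By (\ref{push}) and Steps 1--3, we obtain a tilting complex with endomorphism algebra $\tA/G=A$. Now apply Theorem~\ref{Rickard}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Proposition~\ref{necessary}, applied in both directions, shows that a) implies b). Since standard models exist, b) implies c). By Proposition~\ref{sufficient}, c) implies a).
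\end{proof}

Models and their monodromies depend only on the bound quiver, so we obtain at once:

\begin{cor}
If two string algebras are derived equivalent over one algebraically closed field, then the same bound quivers give derived equivalent algebras over every algebraically closed field.
\end{cor}

Now we turn to finite global dimension.

\begin{proof}[Proof of Theorem~\ref{main_finite}]
Consider any model of a string algebra of finite global dimension.

\smallskip

\emph{Step 1: the mapping class.} For every arc $\alpha$, the complex $R\alpha$ is perfect, so $R_U\alpha=R\alpha$ for large $U$. By Proposition~\ref{formula}, the arc $\varphi_U\alpha$ is then independent of $U$. Call it $\varphi_\infty\alpha$. The map $\varphi_\infty$ commutes with $G$ and preserves end points and disjointness.

Choose disjoint arcs $\delta_i$ which cut $\Sigma$ into a disc. The images of all their lifts under $\varphi_\infty$ are disjoint when made geodesic. So they project to disjoint arcs $\delta'_i$, with the same end points as the $\delta_i$. The identity of $\partial\Sigma$ extends to a diffeomorphism between regular neighbourhoods of $\partial\Sigma\cup\bigcup\delta_i$ and $\partial\Sigma\cup\bigcup\delta'_i$ which sends $\delta_i$ to $\delta'_i$. The complement of the second neighbourhood has connected boundary and Euler characteristic $1$, so it is a disc.

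Thus we obtain a mapping class $\varphi$ with $\varphi\delta_i=\delta'_i$. By construction, it has a lift $\tilde\varphi$ which fixes $\partial\tS$ pointwise and agrees with $\varphi_\infty$ on the lifts of the $\delta_i$. Every arc is a concatenation of such lifts and paths in the boundary, so $\tilde\varphi\alpha=\varphi_\infty\alpha$ for all $\alpha$. The grading of this arc is the one which agrees with that of $\alpha$ near the end points.

\smallskip

\emph{Step 2: $\varphi$ determines the covering.} Let $N=\pi_1(\tS)$. Let $N_\varphi$ be the normal subgroup of $\pi_1(\Sigma)$ generated by the loops $\varphi(\alpha)\alpha^{-1}$, for all paths $\alpha$ with end points on the boundary. By Step 1, $N_\varphi\subset N$.

For the arcs of Lemma~\ref{dual}, we have triangles $LS_x\to\alpha_x\to\tilde\varphi\alpha_x$. By (\ref{class}), the loop $\tilde\varphi(\alpha_x)\alpha_x^{-1}$ has the class $\cl(S_x)$. The $S_x$ generate $\per\tA$ and its Grothendieck group, so these classes span $H_1(\tS;\F)$. Hence $N/N_\varphi$ has no quotient of order two, and its image in any finite $2$-group is trivial. On the other hand, $G$ is residually a finite $2$-group. So $N$ is the intersection of the normal subgroups of $\pi_1(\Sigma)$ of $2$-power index which contain $N_\varphi$.

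\smallskip

\emph{Step 3: comparison.} By Steps 1 and 2, a diffeomorphism $h$ as in the theorem lifts to the coverings and is an equivalence of models.

Conversely, identify the surfaces of two equivalent models. Let $\beta_1,\beta_2$ be parallel copies of $\tilde\varphi'\alpha$, one on each side. Since $\mu=\mu'$, the arc $\tilde\varphi\alpha$ can be made disjoint from both. So it lies in the rectangle between them and is isotopic to $\tilde\varphi'\alpha$. Applying this to lifts of the $\delta_i$ gives $\varphi=\varphi'$.

The theorem now follows from Theorem~\ref{main}.
\end{proof}

\begin{cor}\label{decidable}
Derived equivalence is decidable for string algebras of finite global dimension with $|Q_1|\leq|Q_0|$. In particular, it is decidable for Nakayama algebras of finite global dimension.
\end{cor}

\begin{proof}
The models can be listed by Corollary~\ref{finite}. Their mapping classes can be computed by Step 1 above, taking $U$ to contain the vertices of the finitely many projective resolutions involved. So it suffices to compare two triples $(\Sigma,\eta,\varphi)$ and $(\Sigma,\eta',\varphi')$.

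Let $\mathrm{Mod}$ be the mapping class group of $\Sigma$ with boundary not fixed. It acts on line fields, and by conjugation on mapping classes relative to the boundary. In $\mathrm{Mod}$, the conjugacy problem is solvable \cite{Tao} and generators of centralisers are computable \cite{RSY}. We may thus assume that $\varphi$ and $\varphi'$ have the same image in $\mathrm{Mod}$.

The centraliser of this image changes $\varphi$ only by boundary twists, and it permutes the fractional Dehn twist coefficients \cite{HKM}. So the orbit of $\varphi$ is finite. We can therefore decide whether it contains $\varphi'$, and compute generators of the stabiliser $C$ of $\varphi$. Assume now that $\varphi=\varphi'$.

Consider the homotopy classes of line fields for which $\alpha$ and $\varphi\alpha$ have the same winding number, for all paths $\alpha$ with end points on the boundary. This set is stable under $C$ and contains $\eta$ and $\eta'$. It is a torsor under the classes in $H^1(\Sigma;\Z)$ which vanish on $N_\varphi$. By Step 2 these form the group $\Hom(G,\Z)$, which has rank at most one. So either the set is a point, or $C$ acts on a copy of $\Z$ by computable maps $t\mapsto\pm t+m$. In both cases we can decide whether $\eta$ and $\eta'$ lie in the same orbit.
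\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{APS} C. Amiot, P.-G. Plamondon, S. Schroll, \emph{A complete derived invariant for gentle algebras via winding numbers and Arf invariants}, Selecta Math. 29 (2023).

\bibitem{Asashiba} H. Asashiba, \emph{The derived equivalence classification of representation-finite selfinjective algebras}, J. Algebra 214 (1999).

\bibitem{AG} D. Avella-Alaminos, C. Gei\ss, \emph{Combinatorial derived invariants for gentle algebras}, J. Pure Appl. Algebra 212 (2008).

\bibitem{BGV} V. Bekkert, H. Giraldo, J. A. V\'elez-Marulanda, \emph{Derived tame Nakayama algebras}, arXiv:1910.01494.

\bibitem{BRD} B. Briggs, L. Rubio y Degrassi, \emph{Maximal tori in $HH^1$ and the fundamental group}, arXiv:2109.03704.

\bibitem{BR} M. C. R. Butler, C. M. Ringel, \emph{Auslander--Reiten sequences with few middle terms and applications to string algebras}, Comm. Algebra 15 (1987).

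\bibitem{FM} B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FOS} D. Fosse, S. Oppermann, T. Stai, \emph{Non-piecewise hereditary Nakayama algebras}, arXiv:2310.08346.

\bibitem{HKK} F. Haiden, L. Katzarkov, M. Kontsevich, \emph{Flat surfaces and stability structures}, Publ. Math. IH\'ES 126 (2017).

\bibitem{HS} D. Happel, U. Seidel, \emph{Piecewise hereditary Nakayama algebras}, Algebr. Represent. Theory 13 (2010).

\bibitem{HKM} K. Honda, W. Kazez, G. Mati\'c, \emph{Right-veering diffeomorphisms of compact surfaces with boundary}, Invent. Math. 169 (2007).

\bibitem{HZS} B. Huisgen-Zimmermann, M. Saor\'in, \emph{Geometry of chain complexes and outer automorphisms under derived equivalence}, Trans. Amer. Math. Soc. 353 (2001).

\bibitem{Ladkani} S. Ladkani, \emph{On derived equivalences of lines, rectangles and triangles}, J. London Math. Soc. 87 (2013).

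\bibitem{LP} Y. Lekili, A. Polishchuk, \emph{Derived equivalences of gentle algebras via Fukaya categories}, Math. Ann. 376 (2020).

\bibitem{LMR} H. Lenzing, H. Meltzer, S. Ruan, \emph{Nakayama algebras and Fuchsian singularities}, arXiv:2112.15587.

\bibitem{Opper} S. Opper, \emph{On auto-equivalences and complete derived invariants of gentle algebras}, arXiv:1904.04859.

\bibitem{Opper2} S. Opper, \emph{Autoequivalences of Fukaya categories of surfaces and graded gentle algebras}, arXiv:2510.11543.

\bibitem{OPS} S. Opper, P.-G. Plamondon, S. Schroll, \emph{A geometric model for the derived category of gentle algebras}, arXiv:1801.09659 (revised version, covering graded gentle algebras).

\bibitem{RSY} K. Rafi, N. Selinger, M. Yampolsky, \emph{Centralizers in mapping class group and decidability of Thurston equivalence}, arXiv:1902.02645.

\bibitem{Rickard} J. Rickard, \emph{Morita theory for derived categories}, J. London Math. Soc. 39 (1989).

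\bibitem{Rouquier} R. Rouquier, \emph{Automorphismes, graduations et cat\'egories triangul\'ees}, J. Inst. Math. Jussieu 10 (2011).

\bibitem{Seidel} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem{Seidel2} P. Seidel, \emph{Fukaya $A_\infty$-structures associated to Lefschetz fibrations. I}, arXiv:0912.3932.

\bibitem{ST} P. Seidel, R. Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. 108 (2001).

\bibitem{Sugiyama} S. Sugiyama, \emph{Fukaya categories in Koszul duality theory}, preprint, 2017.

\bibitem{Tao} J. Tao, \emph{Linearly bounded conjugator property for mapping class groups}, Geom. Funct. Anal. 23 (2013).

\end{thebibliography}

\end{document}
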